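\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\def\bC{\mathbb C}\def\bE{\mathbb E}\def\bP{\mathbb P}\def\bR{\mathbb R}\def\bS{\mathbb S}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cN{\mathcal N}\def\cT{\mathcal T}
\def\fg{\mathfrak g}\def\fn{\mathfrak n}\def\bI{\mathbf I}
\def\Gr{\mathrm{Gr}}\def\LG{\mathrm{LG}}\def\Eff{\mathrm{Eff}}
\def\cl#1{\langle #1\rangle}
\def\tw{{\textstyle\bigwedge}}

\begin{document}
\title[Schur rigidity and effective cycles]{Schur rigidity and effective cycles on locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/P$ be an irreducible cominuscule variety, and let $D$ be the dual bounded symmetric domain. The Chern numbers of automorphic bundles attach to each subvariety of an arithmetic quotient $\Gamma\backslash D$ a nonnegative combination of the Schubert classes of $X$. We show that these combinations generate the Schubert cone, up to closure, if and only if every Schur rigid Schubert variety of $X$ is smooth. In all other cases the Chern numbers obey further linear inequalities, independent of $\Gamma$. As an application, the class $\lambda_1\lambda_2-2\lambda_3$ on a toroidal compactification of $\cA_g$, $g\ge3$, which is effective in positive characteristic, is not pseudoeffective over $\bC$.
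\end{abstract}
\maketitle

\section{Introduction}

Let $X=G/P$ be an irreducible cominuscule rational homogeneous variety. Kostant \cite{K1,K2} attached to each Schubert class $\xi_w$ an invariant form $\phi_w$, nonnegative on complex submanifolds, such that every subvariety $Y\subset X$ has homology class
\begin{equation}\label{E:class}
 \cl Y\ =\ \sum_{|w|=\dim Y}\Big(\int_Y\phi_w\Big)\,\xi_w\,.
\end{equation}
The equations $\phi_u=0$, $u\neq w$, make up the Schur differential system. The class $\xi_w$ is \emph{Schur rigid} when the only irreducible varieties solving this system are Schubert varieties. These classes were determined by Robles and The \cite{RT} and Robles \cite{R}.

The forms $\phi_w$ are defined on a single tangent space. They therefore also live on the bounded symmetric domain $D$ dual to $X$, and on its arithmetic quotients $S=\Gamma\backslash D$. Thus \eqref{E:class} assigns a class $\cl Y\in H_\bullet(X,\bR)$ to each algebraic subvariety $Y\subset S$. This class records all the Chern numbers of automorphic bundles on $Y$. The \emph{Schubert inequalities} $\int_Y\phi_w\ge0$ include the Fulton--Lazarsfeld inequalities \cite{FL} for the semipositive Hodge bundles. On $X$ they are sharp, as the Schubert varieties show. Are they sharp on $S$?

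Let $\Eff(D)\subset H_\bullet(X,\bR)$ be the closed convex cone generated by the classes $\cl Y$, for all $Y$ and all $\Gamma$. Call $\xi_w$ \emph{attainable} if it lies in $\Eff(D)$. So $\xi_w$ is unattainable precisely when there is an $\varepsilon>0$, depending only on $D$, such that
\begin{equation}\label{E:gap}
 \sum_{u\ne w}\int_Y\phi_u\ \ge\ \varepsilon\int_Y\phi_w
 \qquad\text{for all $\Gamma$ and all $Y\subset\Gamma\backslash D$ of dimension $|w|$.}
\end{equation}
We will see that the answer is governed by Schur rigidity: \emph{the Schubert inequalities cut out $\Eff(D)$ if and only if every Schur rigid Schubert variety of $X$ is smooth}. This is Corollary \ref{C:sharp}. For Grassmannians the statement holds class by class: \emph{a Schur rigid class is attainable if and only if its Schubert variety is smooth}.

The inequality \eqref{E:gap} says more than that the Schur system has no algebraic solution in $S$. It also rules out sequences of approximate solutions, of unbounded degree and with arbitrary singularities. This is what is needed to control pseudoeffective cones. On the moduli space of abelian varieties we obtain in this way a class that is \emph{effective modulo every good prime, but not pseudoeffective in characteristic zero} (Theorem \ref{T:Ag}).

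\subsection{History}
The study of the Schur system began with Walters \cite{W} and Bryant \cite{Br}. After the classification \cite{RT,R}, Coskun and Robles \cite{CR} represented every multiple of a flexible class by an irreducible variety. For other homogeneous spaces see Hong--Mok \cite{HM} and Ding--Li \cite{DL}. These works concern exact solutions in a compact homogeneous space.

On the locally symmetric side, Keel and Sadun \cite{KS} used the positivity of Chern forms to exclude compact subvarieties of codimension $g$ in the complex moduli space $\cA_g$, $g\ge3$. Such subvarieties exist in characteristic $p$. There the Ekedahl--Oort strata supply many effective tautological classes \cite{vdG,EG,CG}; the contrast with characteristic zero is also noted in \cite[Remark 2.3]{GL}. Nef classes that are not pseudoeffective were found on abelian varieties in \cite{DELV}. Arakelov inequalities and gap phenomena for totally geodesic subvarieties are studied in \cite{VZ,EM}. We know of no earlier inequality of the form \eqref{E:gap}.

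The proof borrows three ideas. Integration over the bundle of highest weight vectors is due to Mok \cite{Mok}. Lemma \ref{L:threshold} is modeled on the proof of Diskant's inequality by Boucksom, Favre and Jonsson \cite{BFJ}. Lemma \ref{L:slope} is a quantitative form of the Bochner argument behind the vanishing theorems of Akizuki--Nakano and Bogomolov \cite{Bo}.

\subsection{Contents}
The main result is Theorem \ref{T:main}, a criterion for unattainability that is uniform in the Lie type. Section \ref{S:list} spells it out for each $X$ and gives the applications to $\cA_g$. Section \ref{S:review} fixes notation, Section \ref{S:main} contains the proofs, and the appendix translates the criterion into linear algebra.

Two questions remain open. Outside the Grassmannians the criterion covers the singular Schur rigid degeneracy loci, but not every singular Schur rigid Schubert variety. Also, $\varepsilon$ is made explicit only for $\cA_3$, and we do not claim that this value is optimal.

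\section{Attainable classes in the irreducible $G/P$}\label{S:list}

Call $X$ \emph{small} if it is a projective space, a Grassmannian $\Gr(2,n)$ or a quadric, and \emph{large} otherwise. The large $X$ are:
\begin{itemize}
\item the Grassmannians $\Gr(k,n)$ with $3\le k\le n-3$;
\item the Lagrangian Grassmannians $\LG(g,2g)$ with $g\ge3$;
\item the spinor varieties $\bS_n=D_n/P_n$ with $n\ge5$;
\item the Cayley plane $E_6/P_6$ and the Freudenthal variety $E_7/P_7$.
\end{itemize}
Theorem \ref{T:small} is proved in Section \ref{S:slices}. The unattainability statements in Theorems \ref{T:Gr}, \ref{T:LG} and \ref{T:spin} follow from Theorem \ref{T:main} and the appendix. Theorems \ref{T:Ag} and \ref{T:A3} are proved in Section \ref{S:Ag}.

\subsection{Small varieties}
\begin{theorem}\label{T:small}
In every $X$, the class of a smooth Schubert variety is attainable. If $X$ is small, then all Schubert classes are attainable.
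\end{theorem}

\subsection{Grassmannians}
A partition $\nu=(n-k\ge\nu_1\ge\dots\ge\nu_k\ge0)$ indexes the Schubert variety
\[
 X_\nu=\{F\in\Gr(k,n)\mid \dim(F\cap\bC^{\,l+\nu_{k+1-l}})\ge l,\ 1\le l\le k\}
\]
of dimension $|\nu|$. It is smooth exactly when $\nu$ is a rectangle.

\begin{theorem}\label{T:Gr}
If $\nu_j-2\ge\nu_{j+1}=\nu_{j+2}>0$ for some $j$, then $\xi_\nu$ is unattainable. In particular, a Schur rigid class $\xi_\nu$ is attainable if and only if $X_\nu$ is smooth.
\end{theorem}

The second assertion follows from the first and Theorem \ref{T:small}. Indeed, by the list in \cite[Section 2.2]{R}, a Schur rigid $\nu$ that is not a rectangle satisfies the hypothesis at its first descent.

\subsection{Lagrangian Grassmannians}
\begin{theorem}\label{T:LG}
Let $F_0\subset\bC^{2g}$ be Lagrangian and let $2\le l\le g-1$. The class of $\{F\in\LG(g,2g)\mid\dim(F\cap F_0)\ge l\}$ is unattainable.
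\end{theorem}

Let $\cA_g$ be the moduli space of principally polarized abelian varieties with full level $N\ge3$ structure. Let $\bar\cA_g$ be a smooth projective toroidal compactification over $\mathbb Z[1/N,e^{2\pi i/N}]$, as in \cite{FC}. Write $\lambda_j=c_j(\bE)$ for the Chern classes of the Hodge bundle.

\begin{theorem}\label{T:Ag}
Let $g\ge3$. For every prime $p\nmid N$, the class $\lambda_1\lambda_2-2\lambda_3$ is represented by an effective $\mathbb Q$--cycle on $\bar\cA_g\otimes\bar{\mathbb F}_p$. On $\bar\cA_g\otimes\bC$ it is not pseudoeffective.
\end{theorem}

\begin{remark}
This cannot happen for curves or for divisors. A curve class that is not pseudoeffective is negative on an ample divisor. A divisor class that is not pseudoeffective is negative on a covering family of curves \cite{BDPP}. Both certificates survive reduction modulo almost every prime.
\end{remark}

For threefolds in $\cA_3$ the Schubert inequalities read $0\le\lambda_3\le\frac14\lambda_1^3$. In this case \eqref{E:gap} takes the following form.

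\begin{theorem}\label{T:A3}
Every threefold $Y\subset\cA_3\otimes\bC$ satisfies $\lambda_3\cdot\bar Y\le\frac14(1-4^{-5})\,\lambda_1^3\cdot\bar Y$.
\end{theorem}

\subsection{Spinor and exceptional varieties}
\begin{theorem}\label{T:spin}
\emph{(a)} Let $3\le l\le n-2$. Let $F_0\subset\bC^{2n}$ be maximal isotropic, with $\dim(F\cap F_0)\equiv l\pmod 2$ for $F\in\bS_n$. The class of $\{F\in\bS_n\mid\dim(F\cap F_0)\ge l\}$ is unattainable.

\emph{(b)} In $E_6/P_6$ and in $E_7/P_7$, the class of the union of the lines through a point is unattainable.
\end{theorem}

\section{Review}\label{S:review}

\subsection{Notation and background}
Let $G$ be simple and simply connected, with maximal torus $H$, simple roots $\alpha_j$ and fundamental weights $\omega_j$. Let $\alpha=\alpha_i$ be the cominuscule root. It is long, and we scale the invariant form so that $(\alpha,\alpha)=2$. We use this form to view weights as elements of $\fg$.

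The root $\alpha$ defines a grading $\fg=\fg_1\oplus\fg_0\oplus\fg_{-1}$. Reversing the signs of \cite{R}, we let $P$ have Lie algebra $\fg_0\oplus\fg_{-1}$ and let $B\subset P$ be the negative Borel subgroup. Then $T:=T_oX=\fg_1$, where $o=P/P$. Let $G_0$ be the Levi factor of $P$ and $K\subset G_0$ its maximal compact subgroup. Write $x\mapsto x^*$ for the Hermitian adjoint on $\fg$.

Let $\Delta_1$ be the set of roots of $T$. Choose root vectors $e_\beta$, $\beta\in\Delta_1$, with $[e_\beta,e_\beta^*]=\beta$. They form an orthonormal basis for a $K$--invariant metric. For a subspace $\Pi\subset T$ with orthonormal basis $x_1,\dots,x_d$, put
\[
 m_\Pi=\textstyle\sum_j[x_j,x_j^*]\in\fg_0\,.
\]
Then $(m_\Pi,y)=\sum_j\langle[y,x_j],x_j\rangle$ for $y\in\fg_0$, and $(m_\Pi,m_\Sigma)\ge0$ for any two subspaces.

Schubert classes correspond to lower ideals $\Delta(w)\subset\Delta_1$. If $\fn_w$ is the span of the $e_\beta$, $\beta\in\Delta(w)$, then $X_w=\overline{\exp(\fn_w)\cdot o}$ is a Schubert variety of class $\xi_w$. Kostant's decomposition into irreducible $G_0$--modules is $\tw^dT=\bigoplus_{|w|=d}\bI_w$, where $\bI_w$ has lowest weight line $\tw^d\fn_w$. In particular $m_{\fn_w}$ is antidominant for $G_0$. The value of $\phi_w$ on a $d$--plane with unit Pl\"ucker vector $\mathbf p$ is a positive constant times the squared norm of the $\bI_w$--component of $\mathbf p$. See \cite{K1,K2,Br,R}.

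Throughout, $J$ denotes a connected subdiagram of the Dynkin diagram containing $i$. It determines a parabolic subgroup $P_J\supset B$ whose Levi factor $L_J$ has simple roots $J$, and a cominuscule variety $X_J=L_J\cdot o$. The tangent space $T_J$ is spanned by the $e_\beta$ with $\beta$ in the set $\Delta_1^J$ of roots supported on $J$. Up to translation, the $X_J$ are the smooth Schubert varieties of positive dimension. Set $\varpi=\sum_{j\notin J}\omega_j$.

\subsection{Automorphic bundles}
Write $D=G_\bR/K$ and $S=\Gamma\backslash D$, with $\Gamma\subset G_\bR$ neat and arithmetic. Let $\bar S$ be a smooth projective toroidal compactification with normal crossing boundary. For a $G_0$--module $U$, let $\cE(U)$ be the canonical extension of the automorphic bundle of the \emph{dual} module \cite{Mum,Ha}. This is a tensor functor, and so it defines a principal $G_0$--bundle $\cE$ on $\bar S$. The bundle $\cT:=\cE(T)$ restricts to $\Omega^1_S$.

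Passing from $X$ to $D$ and dualizing each reverse the sign of curvature. So the invariant Chern forms of $\cE(U)$ are given, in a $K$--frame, by the same expressions as those of $G\times_PU$ on $X$. We use the metric to identify subspaces of a fibre of $\cT$ with subspaces $\Sigma\subset T$. The curvature of $\cT$, traced over $\Sigma$ and over a tangent plane $\Pi$, is then $(m_\Pi,m_\Sigma)$; cf.\ \cite{Mok}.

The flag bundles $\cF=\cE/(B\cap G_0)$ and $\cF_J=\cE/(P_J\cap G_0)$ over $\bar S$ are the counterparts of $G/B$ and $G/(P\cap P_J)$. On $\cF_J$ there is a subbundle $\cT_J\subset\cT$ with fibre $T_J$. A weight $\chi$ defines line bundles on $\cF$ and $G/B$, and we write $\chi$ also for their first Chern classes and forms. The two forms have the same expression, and they are semipositive when $\chi$ is dominant. The horizontal part has eigenvalue $(\chi,\beta)$ on $e_\beta$. In particular $h:=\omega_i$ is the K\"ahler form of $S$.

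A class on $\cF_J$ or on $G/(P\cap P_J)$ is \emph{tautological} if it is the Gysin image of a polynomial in weights. The $\phi_w$ are examples.

\begin{lemma}\label{L:bdry}
Let $\bar V$ be a smooth projective $d$--fold mapping to $\cF_J$. Assume that the preimage $V$ of $S$ is the complement of a normal crossing divisor. Then dominant weights are nef on $\bar V\times_{\cF_J}\cF$, and the tautological numbers of $\bar V$ are the integrals over $V$ of the corresponding invariant forms. Moreover, $c_1(\cN)\cdot h^{d-1}=\int_Vc_1(\cN)\wedge h^{d-1}$ for each subbundle $\cN$ of $\cT|_{\bar V}$ with the induced metric. The integrals converge absolutely.
\end{lemma}

\begin{proof}
Let $f$ be an equation of the boundary. The invariant metrics have logarithmic growth \cite{Mum}. So the induced metrics on the line bundles $\chi$ and $\det(\cT/\cN)$ have local potentials $O(\log\log|f|^{-1})$. For dominant $\chi$, and for $\det(\cT/\cN)$, these potentials are plurisubharmonic off the boundary. They therefore extend, with zero Lelong numbers, and the classes are nef \cite{De}.

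Add a K\"ahler form to a positive combination of these currents. The result has a potential bounded below by $-c(-\log|f|)^{1/2}$, and so it has full Monge--Amp\`ere mass \cite[Proposition 1.6 and Example 2.14]{GZ}. That is, the integral of its top power off the boundary equals the volume of its class. Polarizing this identity and integrating over the flag fibres gives the remaining claims.
\end{proof}

Let $\pi:G/B\to X$ be the projection. If $\tilde Y\subset\cF$ is the preimage of the closure of $Y\subset S$, then the lemma gives
\begin{equation}\label{E:transfer}
 Q\cdot\tilde Y=Q\cdot\pi^*\cl Y\qquad\text{for every polynomial $Q$ in the weights.}
\end{equation}

\subsection{Slices}\label{S:slices}
The translates of $X_J$ are the fibres of $G/(P\cap P_J)\to G/P_J$. Let $\hat X_w$ be the preimage of $X_w$ in $G/(P\cap P_J)$. It is a Schubert variety, so the general fibre of $\hat X_w$ over its image in $G/P_J$ is a translate of a Schubert variety $X_v\subset X_J$.

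\begin{definition}
We call $X_v$ the \emph{$J$--slice} of $X_w$. It is the intersection of $X_w$ with a general one of those translates of $X_J$ that meet $X_w$.
\end{definition}

\begin{lemma}\label{L:cut}
\emph{(a)} If $\eta\in\Eff(D)$ and $Q$ is a product of dominant weights, then $\pi_*(Q\cap\pi^*\eta)\in\Eff(D)$.

\emph{(b)} Suppose that $\xi_w$ is attainable and that the $J$--slice $X_v$ has dimension $d>0$. Then there is a sequence of irreducible $d$--folds in flag bundles $\cF_J$, not lying over the boundary, whose tautological numbers converge after rescaling to those of $X_v\subset X_J\subset G/(P\cap P_J)$. In particular $\xi_v$ is attainable.
\end{lemma}

\begin{proof}
A product of nef classes on $\tilde Y$ is a limit of positive multiples of general complete intersections of very ample divisors. With \eqref{E:transfer} this gives (a).

For (b), note that $\sum_{u\ne w}\int\phi_u$ is additive and nonnegative on effective cycles. So there are \emph{irreducible} $Y_n$ with $\cl{Y_n}\to\xi_w$ after rescaling. Let $k$ be the dimension of the image of $\hat X_w$ in $G/P_J$. Since $\varpi$ is ample on $G/P_J$, the class $\varpi^k\cap[\hat X_w]$ is a positive multiple of $[X_v]$. Cut the preimage of $\bar Y_n$ in $\cF_J$ by $k$ general very ample divisors whose rays are sufficiently close to that of the nef class $\varpi$. The result is irreducible by Bertini's theorem, and \eqref{E:transfer} gives the convergence.
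\end{proof}

\begin{proof}[Proof of Theorem \ref{T:small}]
The classes of $X$ and of a point are attainable. The $J$--slice of $X$ is $X_J$, so the first claim follows. This settles projective spaces.

In a quadric, each Schubert class is proportional to some $h^k\cap[X]$ or is the class of a linear space. In $\Gr(2,n)$, the variety $X_\nu$ is a special Schubert variety of codimension $k=\nu_1-\nu_2$ in $X'=\Gr(2,\nu_1+2)$. Its class is the Segre class $\pi'_*(\omega_1^{k+1}\cap\pi'^*[X'])$, where $\pi'$ is the $\bP^1$--bundle of lines in the tautological plane. Up to a positive factor, both kinds of class have the form in Lemma \ref{L:cut}(a): in the second case, multiply by the top powers of $\omega_3,\omega_4,\dots$ along the remaining flag fibres, or simply repeat the proof of (a) on this $\bP^1$--bundle, on which $\omega_1$ is nef.
\end{proof}

\subsection{Cones}\label{S:cones}
Given a subdiagram $J_0$, let $C=X_v$ be the Schubert variety with
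\[
 \Delta(v)=\{\beta\in\Delta_1^{J_0}\mid(\beta,\alpha)>0\}\,.
\]
It is the union of the lines of $X_{J_0}$ through the point $x_0=s_\alpha\cdot o$, where $s_\alpha$ is the reflection. These lines are parameterized by the closed orbit of the stabilizer of $x_0$ in $\bP T_{x_0}X_{J_0}$ \cite{LM}. We call $C$ a \emph{thick cone} if $X_{J_0}$ is large. In that case the vertex $x_0$ is the only singular point of $C$, and $J_0$ contains every node adjacent to $i$.

Let $C$ be a thick cone. Put $d=\dim C$ and $\kappa=\sum_{\gamma\in\Delta(v)}\gamma$. Then $(\kappa,\alpha)=d+1$. In the simply laced cases the other values of $(\kappa,\beta)$, $\beta\in\Delta_1$, are as follows.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
 X_{J_0} & d & \beta\in\Delta(v)\setminus\{\alpha\} & \beta\notin\Delta(v)\\ \hline
 \Gr(b+1,a+b+2),\ a,b\ge2 & a+b+1 & a+2,\ b+2 & \le\max(a,b)+1\\
 \bS_m,\ m\ge5 & 2m-3 & m+1 & \le m-1\\
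 E_6/P_6 & 11 & 9 & 6\\
 E_7/P_7 & 17 & 13 & 8
\end{array}
\]
In the first row $T$ is a space of matrices, and $\fn_v$ is spanned by the first $a+1$ entries of the first row and the first $b+1$ entries of the first column. In the second row the roots are $\epsilon_j+\epsilon_k$, with $\alpha=\epsilon_1+\epsilon_2$ and $\kappa=(m-1)(\epsilon_1+\epsilon_2)+2(\epsilon_3+\dots+\epsilon_m)$. In the last two rows, the relation $(\beta,\gamma)=1$ makes $\Delta_1$ a strongly regular graph, with parameters $(16,10,6,6)$ and $(27,16,10,8)$ respectively.

In the remaining case $X_{J_0}=\LG(m,2m)$ with $m\ge3$. Here $d=m$, $\alpha=2\epsilon_1$, $(\epsilon_j,\epsilon_j)=\frac12$ and $\kappa=(m+1)\epsilon_1+\epsilon_2+\dots+\epsilon_m$.

\begin{lemma}\label{L:roots}
Let $X_v$ be a thick cone and let $\beta\in\Delta_1\setminus\{\alpha\}$.

\emph{(a)} If $G$ is simply laced, then $(\kappa,\beta)\le d-1$.

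\emph{(b)} If $\beta$ is long, then at least two roots of $\Delta(v)$ are orthogonal to $\beta$.
\end{lemma}

\begin{proof}
Part (a) is read from the table. In the simply laced cases the number of roots in (b) is $d+1-(\kappa,\beta)$ if $\beta\in\Delta(v)$, and $d-(\kappa,\beta)$ otherwise. By the table both are at least two. In type $C$ we have $\beta=2\epsilon_j$ with $j>1$, and the number is at least $m-1$.
\end{proof}

\section{Unattainability}\label{S:main}

\begin{theorem}\label{T:main}
Suppose that the $J$--slice of $X_w$ is the thick cone attached to $J_0\subset J$, where either $J_0=J$ or $G$ is of type $A$. Then $\xi_w$ is unattainable; that is, \eqref{E:gap} holds.
\end{theorem}

\begin{corollary}\label{C:sharp}
The following are equivalent:
\begin{enumerate}
\item[(a)] $\Eff(D)$ is the cone spanned by the Schubert classes;
\item[(b)] every Schur rigid Schubert variety of $X$ is smooth;
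\item[(c)] $X$ is small.
\end{enumerate}
\end{corollary}

\begin{proof}
If $X$ is small, then (a) holds by Theorem \ref{T:small}, and (b) holds by \cite[Sections 2.1 and 2.2]{R}. Let $X$ be large, and let $C$ be the union of the lines through a point. Theorem \ref{T:main}, with $J=J_0$ the whole diagram, shows that (a) fails.

The singular variety $C$ appears in the lists of Schur rigid classes in \cite[Section 2]{R}, so (b) fails too. In the notation used there, it is $\tilde\lambda=(1^{k-1},n-k)$ in $\Gr(k,n)$, $\tilde\lambda=(1^{g-1},g)$ in $\LG(g,2g)$, and $\lambda=(3,\dots,n,2n-1,2n)$ in $\bS_n$. In the exceptional cases it is the circled node of dimension $11$ and degree $12$, respectively of dimension $17$ and degree $78$.
\end{proof}

\begin{corollary}
Let $w$ be as in Theorem \ref{T:main}, and let $w^*$ index the Poincar\'e dual Schubert class. If $S$ is compact, then the class of the nonnegative form $\phi_{w^*}$ is not pseudoeffective on $S$.
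\end{corollary}

\begin{proof}
The map $Y\mapsto\cl Y$ extends linearly to numerical classes. It takes pseudoeffective classes into $\Eff(D)$, and it takes $\phi_{w^*}\cap[S]$ to a positive multiple of $\xi_w$.
\end{proof}

\subsection{Outline of the proof of Theorem \ref{T:main}}
Let $C=X_v$ be the slice and $d=\dim C\ge3$. Suppose that $\xi_w$ is attainable. Let $\bar V$ run through log resolutions of the $d$--folds given by Lemma \ref{L:cut}(b). The symbol $o(1)$ refers to this sequence. We may assume that $h^d\cdot\bar V>0$, so that $V\to S$ is generically an immersion. Since $\varpi$ and the $\phi_u$, $u\ne v$, vanish on $C$, we have
\begin{equation}\label{E:small}
 \varpi\,h^{d-1}=o(1)\,h^d\quad\text{and}\quad\int_V\phi_u=o(1)\,h^d\ \ (u\ne v)\qquad\text{on }\bar V.
\end{equation}

Define the slope of a sheaf on $\bar V$ by
\[
 \mu(\cN)=\frac{c_1(\cN)\,h^{d-1}}{\operatorname{rk}(\cN)\,h^d}\,.
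\]
The curve class $h^{d-1}$ is movable. So Harder--Narasimhan filtrations exist, and they are compatible with tensor products and with birational modifications \cite{GKP}. We will show that, for a constant $c>0$,
\begin{align}
 \mu_{\max}(\cT_J)&\ \ge\ 1-o(1)\,,\label{E:lower}\\
 \mu_{\max}(\cT_J)&\ \le\ 1-c+o(1)\,.\label{E:upper}
\end{align}
These are incompatible, which proves the theorem.

The bound \eqref{E:lower} is the numerical shadow of the rulings of $C$, which span a subsheaf $\mathcal O(1)\subset TX_J|_C$. It uses only nefness and intersection numbers. The bound \eqref{E:upper} has no analog in $X$. It holds because, on $S$, sections of $\cT$ are differential forms.

\subsection{Proof of the lower bound}

\begin{lemma}\label{L:threshold}
Let $\zeta$ and $h$ be nef classes on a smooth projective variety of dimension $n\ge2$. Suppose that $z_j=\zeta^{n-j}h^j>0$ for $j=0,1,2$. Put $\tau=\sup\{t\mid\zeta-th\text{ is big}\}$. Then $\tau\le z_1/z_2$ and
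\[
 z_0\ \le\ \frac{z_1^2}{z_2}\Big(1-\big(1-\tau z_2/z_1\big)^n\Big)\,.
\]
\end{lemma}

\begin{proof}
The first claim is the inequality $(\zeta-\tau h)\zeta^{n-2}h\ge0$. By the differentiability of the volume \cite[Theorem A]{BFJ},
\[
 z_0=n\int_0^\tau\big\langle(\zeta-th)^{n-1}\big\rangle\cdot h\ dt\,.
\]
The integrand is the supremum of $N^{n-1}h$ over the nef classes $N$, on birational models, for which $\zeta-th-N$ is pseudoeffective. For such $N$, the Khovanskii--Teissier inequality \cite[Theorem 1.6.3]{La} gives
\[
 (N^{n-1}h)\,z_1^{\,n-2}\ \le\ (N\zeta^{n-2}h)^{n-1}\ \le\ (z_1-tz_2)^{n-1}.
\]
Integrating from $0$ to $\tau$ gives the result.
\end{proof}

Let $\theta$ be the highest root of $\Delta_1^J$. Let $M$ be the closed orbit of $L_J\cap G_0$ on the lines of $T_J^*$. The associated bundle $Z_J\to X_J$ with fibre $M$ is a flag variety of $L_J$. Its points are the pairs $(x,[e])$, where $e\in T_x^*X_J\subset\operatorname{Lie}(L_J)$ is conjugate to a long root vector. The class $\theta$ is the pullback of $\mathcal O(1)$ under $q(x,[e])=[e]$. Let $Z_C$ be the restriction of $Z_J$ to $C$, and put $n=\dim Z_C$.

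\begin{lemma}\label{L:model}
On $Z_C$ we have $\theta^n=\theta^{n-1}h=\theta^{n-2}h^2>0$.
\end{lemma}

\begin{proof}
The vectors $[e_\gamma,e_\alpha^*]\in\fg_0$, $\gamma\in\Delta(v)$, are nonzero and have distinct weights. So $q|_{Z_C}$ is an immersion at $(o,[e_\alpha^*])$, and $\theta^n>0$.

In the minimal embedding $X\subset\bP^N$, the vertex $x_0$ defines a section of $T\bP^N(-1)$. It vanishes only at $x_0$ and is tangent to the lines through $x_0$. Along $C$ it takes values in $TX_J(-1)$. Pairing it with $e$ gives a section of $\theta-h$ on $Z_C$; let $E$ be the zero divisor. It suffices to show that $\dim q(E')\le n-3$ for each component $E'$ of $E$, for then $E\,\theta^{n-1}=E\,\theta^{n-2}h=0$.

The stabilizer of $C$ in $L_J$ contains a Borel subgroup $B'\supset H$. It fixes $x_0$, and hence preserves $E$. So $E'$ has an open $B'$--orbit, and this orbit contains an $H$--fixed point $(x,[e])$. We have $x\ne x_0$, because the fibre over $x_0$ has codimension $d>1$. The Weyl group of the stabilizer of $x_0$ in $L_{J_0}$ permutes the other $H$--fixed points of $C$ transitively. So we may assume that $x=o$ and $e=e_\beta^*$, with $\beta\in\Delta_1^J$ long. The ruling through $o$ has direction $e_\alpha$, whence $\beta\ne\alpha$.

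Lemma \ref{L:roots}(b) gives distinct $\gamma_1,\gamma_2\in\Delta(v)$ orthogonal to $\beta$. Since $\beta$ is long, $[e_{\gamma_j},e_\beta^*]=0$. Thus the points
\[
 \big(\exp(t_1e_{\gamma_1}+t_2e_{\gamma_2})\cdot o\,,\ [e_\beta^*]\big)
\]
form a surface in $Z_C$ that is contracted by $q$. The class $\theta-h$ is negative on every curve in the closure of this surface, so the surface lies in $E$. It lies in $E'$, because no other component meets the open orbit. By equivariance all fibres of $q$ on that orbit have dimension at least two. Hence $\dim q(E')\le n-3$.
\end{proof}

Now let $Z\to\bar V$ be the bundle with fibre $M$ associated to $\cT_J$. Fix $r$ so that $\zeta=\theta+r\varpi$ is dominant; then $\zeta$ is nef on $Z$. The numbers $z_j=\zeta^{n-j}h^j$ are tautological numbers of $\bar V$, and $\varpi$ vanishes on $X_J$. By Lemma \ref{L:model}, the ratios $z_0/z_1$ and $z_1/z_2$ tend to $1$. Lemma \ref{L:threshold} gives
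\[
 \tau\ \ge\ \frac{z_1}{z_2}\Big(1-\big(1-z_0z_2/z_1^2\big)^{1/n}\Big)\ =\ 1-o(1)\,.
\]
For rational $t<\tau$, some multiple $k(\zeta-th)$ has a nonzero section. The direct image of $k\theta$ on $\bar V$ is the $k$--th Cartan power of $\cT_J$, which is a direct summand of $\cT_J^{\otimes k}$. So $\cT_J^{\otimes k}$ contains a line bundle of class $k(th-r\varpi)$. Therefore $\mu_{\max}(\cT_J)\ge t-r\,\varpi h^{d-1}/h^d$. With \eqref{E:small}, this proves \eqref{E:lower}.

\subsection{Proof of the upper bound}
Let $\Pi,\Sigma\subset T$ have dimensions $d$ and $s$. Let $\delta\in[0,1]$ be the determinant of the composite of orthogonal projections $\Sigma\to\Pi\to\Sigma$. Define
\[
 \Phi(\Pi,\Sigma)\ =\ (m_\Pi,m_\Sigma)-\delta\,(m_{\Pi_0},m_\Sigma)\,,\qquad\Pi_0=\Pi\cap\Sigma^\perp.
\]
Where $\delta>0$, the space $\Pi_0$ has dimension $d-s$ and varies continuously. So $\Phi$ is continuous.

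\begin{lemma}\label{L:slope}
Let $\bar V$ be as in Lemma \ref{L:bdry}, with $h^d>0$. Let $\cN\subset\cT|_{\bar V}$ be a subbundle of rank $s$. Where $V\to S$ is an immersion, let $\Pi$ be the tangent plane and $\Sigma$ the fibre of $\cN$. Then
\[
 c_1(\cN)\cdot h^{d-1}\ \le\ \frac1d\int_V\Phi(\Pi,\Sigma)\,h^d.
\]
\end{lemma}

\begin{proof}
The first Chern form of $\cN$ is $R-\sigma$. Here $R$ is the curvature of $\cT$ traced over $\Sigma$, and $\sigma\ge0$ is the contribution of the second fundamental form. By Lemma \ref{L:bdry},
\begin{equation}\label{E:CW}
 d\;c_1(\cN)\cdot h^{d-1}=\int_V\big((m_\Pi,m_\Sigma)-\operatorname{tr}_\Pi\sigma\big)\,h^d,
\end{equation}
and $\operatorname{tr}_\Pi\sigma$ is integrable. If $s\ge d$, the second term of $\Phi$ is zero and we are done. Assume $s<d$.

The map $\cN\subset\Omega_S^1|_V\to\Omega^1_V$ gives a holomorphic $s$--form $\eta$ with values in $\det\cN^*$. Let $\Psi=i^{s^2}\eta\wedge\bar\eta$, contracted with the metric. Up to a positive constant, $\Psi$ is $\delta$ times the unit volume form of $\Pi/\Pi_0$. Computing in a holomorphic frame of $\det\cN$ that is normal at a given point, we find that $dd^c\Psi-\Psi\wedge c_1(\cN)$ is a positive multiple of $i^{(s+1)^2}\partial\eta\wedge\overline{\partial\eta}$. Hence
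\[
 \Psi\wedge(R-\sigma)\wedge h^{d-s-1}\ \le\ dd^c\Psi\wedge h^{d-s-1}.
\]

The forms $h$ and $\Psi$ are bounded for a metric of Poincar\'e type on $V$, and such a metric has finite volume. Choose cutoff functions $\rho_k\nearrow1$ with compact support, equal to $1$ on compact sets exhausting $V$, and with $dd^c\rho_k$ uniformly bounded. (Take functions of $\log\log|f|^{-1}-k$.) Multiply the last inequality by $\rho_k$ and integrate by parts. The right side tends to zero. In the limit,
\[
 \int_V\delta\,(m_{\Pi_0},m_\Sigma)\,h^d\ \le\ \int_V\delta\operatorname{tr}_{\Pi_0}\sigma\ h^d\ \le\ \int_V\operatorname{tr}_\Pi\sigma\ h^d.
\]
Substituting this into \eqref{E:CW} proves the lemma.
\end{proof}

\begin{lemma}\label{L:pointwise}
Keep the hypotheses of Theorem \ref{T:main}. Let $\Pi\subset T_J$ be a $d$--plane whose unit Pl\"ucker vector $\mathbf p$ lies in $\bI_v$. Let $\Sigma=T_{J'}$ for some $J'\subset J$, and put $s=\dim\Sigma$. Then $\Phi(\Pi,\Sigma)<sd$.
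\end{lemma}

\begin{proof}
\emph{The case $s\ge2$.} We have $\Phi\le(m_\Pi,m_\Sigma)=\langle m_\Sigma\cdot\mathbf p,\mathbf p\rangle$. The element $m_\Sigma$ is antidominant, and $\kappa$ is the lowest weight of $\bI_v$. So the largest eigenvalue of $m_\Sigma$ on $\bI_v$ is
\[
 (\kappa,m_\Sigma)=\sum_{\beta\in\Delta_1^{J'}}(\kappa,\beta)\,.
\]
In type $C$ we have $\Sigma=\mathrm{Sym}^2\bC^j$ with $2\le j\le m=d$. The sum is $\frac12(j+1)(m+j)$, which is less than $\frac12(j+1)jm=sd$ because $m\ge3$.

In the simply laced cases, Lemma \ref{L:roots}(a) bounds the sum by $d+1+(s-1)(d-1)=sd-(s-2)$. So we are done unless $s=2$ and $\mathbf p$ lies in the top eigenspace of $m_\Sigma$. That eigenspace is generated from $\tw^d\fn_v$ by the centralizer of $m_\Sigma$ in $G_0$. The centralizer preserves $\Sigma$, and $\Sigma\subset\fn_v$. So $\mathbf p$ is divisible by $\tw^2\Sigma$; that is, $\Sigma\subset\Pi$. Then $\delta=1$ and $\Phi=(m_\Sigma,m_\Sigma)=6$. This is less than $2d$, since $d\ge5$.

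\emph{The case $s=1$.} Now $\Sigma=\bC e_\alpha$ and $m_\Sigma=\alpha$. Write $T=\Sigma\oplus T^1\oplus T^0$, where $\alpha$ acts by $2$, $1$ and $0$. Let $y\ge0$ be the trace over $\Pi$ of the projection to $T^0$. Then $(m_\Pi,\alpha)=d+\delta-y$. If $\delta>0$, then $(m_{\Pi_0},\alpha)\ge d-1-y$. Thus, for any $d$--plane,
\begin{equation}\label{E:line}
 \Phi\ \le\ d-\delta(d-2)-(1-\delta)\,y\,.
\end{equation}
So $\Phi<d$ unless $\delta=y=0$, that is, unless $\Pi\subset T^1$. If $J=J_0$ this is impossible, because $\dim(T^1\cap T_J)=d-1$.

In type $A$, write $T=U\otimes U'$ with bases $u_j$ and $u'_l$, so that $e_\alpha=u_1\otimes u_1'$. The space $T^1$ is spanned by the $u_1\otimes u'_l$ and the $u_j\otimes u_1'$ with $j,l>1$. A weight vector of $\bI_v$ has degree at most $a+1$ in $u_1$ and at most $b+1$ in $u_1'$. Suppose that $\bI_v\cap\tw^dT^1\ne0$. This intersection contains a weight vector, which is a wedge of $d=a+b+1$ of the basis vectors above. By symmetry we may assume that $a+1$ factors are of the first kind and $b$ of the second. Choose $j$ so that $u_j\otimes u_1'$ occurs, and apply the root vector $u_j\mapsto u_1$. The result is a nonzero vector of $\bI_v$ of degree $a+2$ in $u_1$, a contradiction.
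\end{proof}

We now prove \eqref{E:upper}. On $\Gr(d,T)$ define
\[
 F(\Pi)=(m_\Pi,\varpi)+\sum_{u\ne v}\frac{\phi_u|_\Pi}{h^d|_\Pi}\,.
\]
This function is continuous and nonnegative. It vanishes exactly when $\Pi\subset T_J$ and $\mathbf p\in\bI_v$. By Lemma \ref{L:pointwise} and compactness, there are constants $c,c'>0$ such that
\begin{equation}\label{E:compact}
 \frac{\Phi(\Pi,T_{J'})}{d\,\dim T_{J'}}\ \le\ 1-c+c'F(\Pi)
 \qquad\text{for all $\Pi$ and all $J'\subset J$.}
\end{equation}

Let $\cN\subset\cT_J$ be the maximal destabilizing subsheaf on $\bar V$. After blowing up we may assume that it is a subbundle. The bundle $\cT_J$ is associated to a principal bundle for the reductive group $L_J\cap G_0$. The Harder--Narasimhan filtrations of the associated bundles are functorial and respect tensor products. So at the geometric generic point they are all defined by one rational cocharacter \cite[IV.2.4]{Sa}, which we may conjugate to be antidominant. Its top eigenspace in $T_J$ is then $T_{J'}$ for some $J'\subset J$.

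The orbit of $T_{J'}$ is closed, and $L_J\cap K$ acts transitively on it. So at each point of $V$ there is a $K$--frame in which $\cT_J$ and $\cN$ have fibres $T_J$ and $T_{J'}$. By Lemma \ref{L:slope} and \eqref{E:compact},
\[
 \mu(\cN)\ \le\ 1-c+\frac{c'}{h^d}\Big(d\,\varpi h^{d-1}+\sum_{u\ne v}\int_V\phi_u\Big).
\]
With \eqref{E:small} this gives \eqref{E:upper}, and Theorem \ref{T:main} is proved.\qed

\subsection{Proofs of Theorems \ref{T:Ag} and \ref{T:A3}}\label{S:Ag}
Here $X=\LG(g,2g)$, and $\bE$ corresponds to the dual of the tautological bundle. We have $\cT=\mathrm{Sym}^2\bE$, $h=\lambda_1$ and $\lambda_1^2=2\lambda_2$.

\begin{proof}[Proof of Theorem \ref{T:Ag}]
In characteristic $p$, let $W\subset\bar\cA_g$ be the closure of the locus with $a$--number at least two. It has codimension three, and by \cite{vdG} and \cite[Section 12]{EG} its class is
\[
 [W]=(p-1)(p^2+1)\lambda_1\lambda_2-2(p^3-1)\lambda_3\,.
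\]
Hence
\[
 (p^3-1)(\lambda_1\lambda_2-2\lambda_3)=[W]+\tfrac12p(p-1)\lambda_1^3\,.
\]
The right side is effective, because $\lambda_1$ is semiample \cite[V.2]{FC}.

Over $\bC$, the $\lambda$--numbers define a class $\cl Y$ for every subvariety $Y\subset\bar\cA_g$. This class lies in $\Eff(D)$ even when $Y$ is contained in the boundary. Indeed, on a smooth alteration of $Y$, the semi-abelian scheme is an extension of a generically abelian semi-abelian scheme by a split torus \cite[I.2.9]{FC}. Replace the extension by the product with a constant principally polarized abelian variety of the same dimension as the torus. This does not change the $\lambda_j$. After a further alteration, the new family is pulled back by a map to $\bar\cA_g$ whose image meets $\cA_g$.

So every pseudoeffective class on $\bar\cA_g$ maps into $\Eff(D)$. On $X$, the polynomial $c_1c_2-2c_3$ is the class of $\{F\mid\dim(F\cap F_0)\ge2\}$ \cite{Pr}. By proportionality \cite{Mum}, $\lambda_1\lambda_2-2\lambda_3$ maps to a positive multiple of this Schubert class. That class is unattainable by Theorem \ref{T:LG}.
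\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A3}]
Work on a log resolution of $\bar Y$, and divide all numbers by $\lambda_1^3$. We may assume that $\lambda_3>0$, and that the maximal destabilizing subsheaf $\cN\subset\bE$ is a subbundle. Put $\mu=\mu(\cN)$.

On the fivefold $\bP(\bE)$ of rank one quotients, the class $\zeta=\mathcal O(1)$ has $(z_0,z_1,z_2)=(\lambda_3,\frac12,1)$. As in the proof of \eqref{E:lower}, $\tau\le\mu$. Lemma \ref{L:threshold} gives $\lambda_3\le\frac14\big(1-(1-2\tau)^5\big)$. So the theorem holds if $\mu\le\frac38$.

If $\cN$ has rank three, then $\mu=\frac13$. If it has rank one, apply Lemma \ref{L:slope} and \eqref{E:line} to $\cN^2\subset\cT$. Since $\dim T^1=2$, we have $y\ge1-\delta$. Thus $\Phi\le2+\delta-\delta^2\le\frac94$, and $2\mu\le\frac34$.

There remains the case that $\cN$ has rank two and $\mu>\frac38$. Then $x=c_1(\bE/\cN)$ is nef and $x\lambda_1^2<\frac14$. The Khovanskii--Teissier inequality gives $x^3\le(x\lambda_1^2)^3$. Therefore
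\[
 \lambda_3=\lambda_2x-\lambda_1x^2+x^3<\tfrac18+\tfrac1{64}\,,
\]
which is smaller than the asserted bound.
\end{proof}

\appendix
\section{Geometric descriptions of the slices}

A slice of a slice is a slice, so we may delete one end node of the diagram at a time.

\subsection{Grassmannians}
If $J$ omits the first node, then the translates of $X_J$ are the varieties $\{F\mid F\supset\ell\}$, where $\ell$ is a line. Every $F\in X_\nu$ lies in $\bC^{k+\nu_1}$. A general line $\ell$ in a general such $F$ does not lie in $\bC^{k+\nu_1-1}$. Hence $F\mapsto F\cap\bC^{k+\nu_1-1}\simeq F/\ell$ identifies the slice with the Schubert variety of $(\nu_2,\dots,\nu_k)$. So this slice deletes the first row of $\nu$. Dually, omitting the last node deletes the first column.

Let $j$ be as in Theorem \ref{T:Gr}. Put $a=\nu_j-\nu_{j+1}\ge2$, and let $b\ge2$ be the number of parts equal to $\nu_{j+1}$. Deleting $j-1$ rows and then $\nu_{j+1}-1$ columns leaves the hook $(a+1,1^b)$. This is the thick cone with $X_{J_0}=\Gr(b+1,a+b+2)$. So Theorem \ref{T:Gr} follows from Theorem \ref{T:main}.

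\subsection{Lagrangian Grassmannians and spinor varieties}
Let $X_w=\{F\mid\dim(F\cap F_0)\ge l\}$, and let $J$ omit the first node. The translates of $X_J$ are the varieties $\{F\mid F\supset\ell\}$ with $\ell$ isotropic. They parameterize the maximal isotropic subspaces $F/\ell$ of $\ell^\perp/\ell$. A general line $\ell$ in a general $F\in X_w$ does not lie in $F_0$. Put $F_0'=(F_0\cap\ell^\perp+\ell)/\ell$. For every $F\supset\ell$ we have
\[
 (F/\ell)\cap F_0'=(F\cap F_0+\ell)/\ell\ \simeq\ F\cap F_0\,.
\]
So the slice is a locus of the same kind, with the same $l$, in rank one less.

Continue until the ambient variety is $\LG(l+1,2l+2)$, respectively $\bS_{l+2}$. The condition then says that $F$ lies on a line through the fixed subspace. These varieties are large when $l\ge2$, respectively $l\ge3$. So Theorem \ref{T:main} applies with $J=J_0$, and gives Theorems \ref{T:LG} and \ref{T:spin}(a). For Theorem \ref{T:spin}(b), take $J=J_0$ to be the whole diagram.

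\end{document}
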